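\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\iso}{\mathrm{iso}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Open PIC1 four-manifolds are aspherical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Topping has conjectured that every complete non-compact PIC1 manifold is diffeomorphic to Euclidean space. We prove that in dimension four the universal cover of such a manifold is contractible. This settles the homotopy version of the conjecture for simply connected four-manifolds, with no assumption of bounded curvature, non-collapsing or volume growth. The proof exhausts the product of the manifold with a line by domains whose boundaries are conformal to closed manifolds of positive isotropic curvature. In every dimension at least four, we also show that the universal cover is diffeomorphic to Euclidean space if the volume growth is subquadratic along a sequence of radii.
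\end{abstract}

\maketitle

\section{Introduction}

The topology of open three-manifolds of positive Ricci curvature was determined in \cite{SY82}. Here and below, \emph{open} means connected, complete, non-compact and without boundary.

\begin{thm}[Schoen--Yau]\label{SY}
An open three-manifold with $\Ric>0$ is diffeomorphic to $\R^3$.
\end{thm}

This paper concerns the higher-dimensional problem, in which the Ricci curvature is replaced by a condition of Micallef and Moore \cite{MM}. We write $R_{ijij}$ for sectional curvatures. A manifold of dimension $n\geq4$ is \emph{PIC1} at a point if
\begin{equation}\label{PIC1}
R_{1313}+\lambda^2R_{1414}+R_{2323}+\lambda^2R_{2424}-2\lambda R_{1234}>0
\end{equation}
for every orthonormal four-frame at that point and every $\lambda\in[0,1]$. It is \emph{weakly PIC1} if the non-strict inequality holds everywhere. For $\lambda=1$, the left-hand side is the \emph{isotropic curvature} of the frame, and a manifold is \emph{PIC} if all its isotropic curvatures are positive. Manifolds with $2$-positive curvature operator are PIC1, and the three-dimensional version of PIC1 is $\Ric>0$. In particular, PIC1 allows some sectional curvatures to be negative.

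Closed PIC1 manifolds are diffeomorphic to spherical space forms \cite{Brendle}. Topping has conjectured that open PIC1 manifolds are diffeomorphic to $\R^n$; see \cite[Section 5]{Topping}, and \cite{CLL} for a recent discussion.

\begin{thm}[Main theorem]\label{main}
Suppose $(M^4,g)$ is open and weakly PIC1, and is PIC1 at some point. Then the universal cover $\tilde M$ is contractible, and $\tilde M\times\R$ is diffeomorphic to $\R^5$. Moreover, $\pi_1(M)$ is isomorphic to a subgroup of $\mathbb{Q}$.
\end{thm}

Thus a complete simply connected PIC1 four-manifold is either diffeomorphic to $S^4$ or contractible. Strictness at a point cannot be omitted, as $S^2\times\R^2$ and $S^3\times\R$ show.

The earlier results towards the conjecture all use a further hypothesis. The case of positive sectional curvature is the theorem of Gromoll and Meyer \cite{GM}, and He and Lee \cite{HL} proved the conjecture under Euclidean volume growth. Lee and Topping \cite{LT} showed that there is no non-flat open PIC1 pinched manifold of non-negative complex sectional curvature, and the last hypothesis was removed in \cite{DLSST}. Work of Wu \cite{Wu} and Shen \cite{Shen} controls the homotopy type if the Busemann function is proper. Properness can fail under positive Ricci curvature \cite{PW}, and we do not use it.

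Our strategy loosely resembles that of \cite{LT}. Rather than flow $M$ directly, one constructs approximations over an exhaustion whose curvature lies, up to a controlled error, in a cone preserved by Ricci flow. The uniform estimates come from the non-compactness of $M$ instead of from non-collapsing. The curvature estimates of \cite{LT} need pinching and are not available here. We therefore pass to the larger PIC cone, for which Ricci flow with surgery classifies the closed four-manifolds. The difficulty is then to close up a piece of $M$ without leaving that cone, and the following theorem does so.

\begin{thm}\label{existence}
Suppose $(M^4,g)$ is as in Theorem \ref{main}. Then every compact subset of $M\times\R$ lies in a compact smooth domain whose boundary is connected and has induced metric conformal to a PIC metric.
\end{thm}

The boundaries are weighted minimal hypersurfaces. The Gauss equation produces an error $|A|^2-\frac12H^2$ in their isotropic curvature. Stability controls this error, with exactly the constant that a conformal change can absorb.

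Theorem \ref{existence} also carries information about the smooth structure.

\begin{cor}\label{embed}
Suppose $(M^4,g)$ is as in Theorem \ref{main}, is simply connected, and has at most quadratic volume growth. Then every compact domain in $M$ embeds smoothly in $S^4$.
\end{cor}

Below quadratic growth, a different argument determines the diffeomorphism type of the universal cover in all dimensions.

\begin{thm}\label{slow}
Suppose $(M^n,g)$, $n\geq4$, is open and PIC1, and
$$\liminf_{r\to\infty}r^{-2}\,\Vol\,B(p,r)=0$$
for some $p\in M$. Then $\tilde M$ is diffeomorphic to $\R^n$.
\end{thm}

Under linear volume growth, Busemann functions are proper by a theorem of Sormani \cite{Sormani}, and \cite{Wu,Shen} apply. The new ingredient in Theorem \ref{slow} is a quadratic lower bound on volume that needs no non-collapsing.

\begin{rem}
These results fall short of the full conjecture, even for $n=4$. We do not prove that $\pi_1(M)$ is trivial, and outside the setting of Theorem \ref{slow} we do not prove that $\tilde M$ is homeomorphic to $\R^4$.
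\end{rem}

Several of our tools have a long history. Deducing a conformal curvature condition from stability is the method of Schoen and Yau \cite{SY79} and of Fischer-Colbrie and Schoen \cite{FCS}. Our hypersurfaces are modelled on the horizons of harmonic conformal factors studied by Bray \cite{Bray}. The link between $|A|^2\leq\frac12H^2$ and isotropic curvature is familiar from sphere theorems for submanifolds, for example \cite{GX}. Cabezas-Rivas and Wilking \cite{CRW} constructed closed approximations by doubling convex sets, which requires non-negative sectional curvature.

\section{Curvature cones}\label{cones}

In this section we collect the facts about isotropic curvature that we need. A manifold $M$ is weakly PIC1 if and only if $M\times\R$ has non-negative isotropic curvature. It is PIC1 at $p$ if and only if $M\times\R$ has positive isotropic curvature along $\{p\}\times\R$; see \cite{MM,Brendle}. Taking $\lambda=0$ in \eqref{PIC1}, we see that a weakly PIC1 manifold satisfies
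\begin{equation}\label{Ric2}
R_{1313}+R_{2323}\geq0
\end{equation}
for all orthonormal $e_1,e_2,e_3$. Hence $\Ric\geq0$. Both inequalities are strict at PIC1 points.

For a four-manifold $(\Gamma,h)$, let $\iso_h$ be the continuous function giving the least isotropic curvature at each point.

\begin{lma}\label{gauss}
Let $(\Gamma^4,h)$ be a hypersurface with second fundamental form $A$ and mean curvature $H=\operatorname{tr}A$. At a point where all ambient isotropic curvatures are at least $a$,
$$\iso_h\geq a+\tfrac12H^2-|A|^2.$$
\end{lma}

\begin{proof}
Fix an orthonormal frame of $\Gamma$, and set $s=A_{11}+A_{22}$, $t=A_{33}+A_{44}$ and $m=A_{13}^2+A_{14}^2+A_{23}^2+A_{24}^2$. By the Gauss equation, the intrinsic isotropic curvature of the frame is the ambient one plus
$$st-(A_{13}+A_{24})^2-(A_{14}-A_{23})^2\geq st-2m.$$
Now use $|A|^2\geq\frac12s^2+\frac12t^2+2m$ and $H=s+t$.
\end{proof}

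The next lemma is well known; compare \cite{MW,CTZ}.

\begin{lma}\label{conformal}
Suppose $(\Gamma^4,h)$ is closed and connected, and
$$\int_\Gamma 2|\nabla\varphi|^2+\iso_h\,\varphi^2>0$$
for all non-zero $\varphi\in W^{1,2}(\Gamma)$. Then $h$ is conformal to a PIC metric.
\end{lma}

\begin{proof}
In dimension four, the isotropic curvature of a frame is $\frac13\scal$ plus a linear expression in the Weyl tensor. The conformal transformation laws therefore give
$$\iso_{w^2h}=w^{-3}(-2\Delta w+\iso_h\,w).$$
By hypothesis the first eigenvalue of $-2\Delta+\iso_h$ is positive. This remains true when $\iso_h$ is replaced by a slightly smaller smooth function, and we take $w$ to be a positive first eigenfunction of the resulting operator.
\end{proof}

Ricci flow enters through the following classification.

\begin{thm}[Hamilton \cite{Hamilton}, Chen--Zhu \cite{CZ}, Chen--Tang--Zhu \cite{CTZ}]\label{closed}
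A closed connected PIC four-manifold has a finite cover diffeomorphic to $S^4$ or to a connected sum of copies of $S^1\times S^3$.
\end{thm}

In particular, such a manifold has $H_2(\,\cdot\,;\R)=0$, which also follows from the Bochner formula \cite{MW}, and its universal cover is diffeomorphic to an open subset of $S^4$.

\section{A priori estimates under non-negative Ricci curvature}\label{apriori}

Throughout this section, $M^4$ is open with $\Ric\geq0$, and $p\in M$. We write $N=M\times\R$, with coordinate $z$ on the second factor, and set
$$o=(p,0),\qquad Q_r=B(p,r)\times(-r,r).$$
We denote volume by $|\cdot|$. Since $M$ has infinite volume \cite{Yau76},
\begin{equation}\label{superlinear}
r^{-1}|B(o,r)|\geq|B(p,r/2)|\to\infty\quad\text{as }r\to\infty.
\end{equation}
We fix a smooth function $V\geq0$ on $M$, compactly supported in $B(p,1)$, with $V(p)>0$. We also view $V$ as a function on $N$.

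We first construct the weight. The point is that the potential $V$, however small, makes the Green function square integrable on horizontal slices.

\begin{lma}\label{weight}
There is a smooth function $u:N\to(0,1)$ with the following properties.
\begin{enumerate}
\item[(i)] Outside $Q_1$ we have $u=G/(1+G)$, where $G>0$ and $\Delta G=VG$. In particular, $\Delta u\leq Vu$ there.
\item[(ii)] For every $\e>0$ there is a bounded open set $Q\supset Q_1$ such that $\partial Q$ has finite area and $\int_{\partial Q}u^2<\e$.
\end{enumerate}
\end{lma}

\begin{proof}
Consider the non-negative self-adjoint operator $L=-\Delta+V$ on $L^2(M)$, and let $\mu$ be the spectral measure of the vector $V\in L^2(M)$. For $\delta>0$, the function $\eta=(L+\delta)^{-1}V$ satisfies
$$\Big(\int_M V\eta\Big)^2\leq\int_M V\cdot\int_M V\eta^2\leq\int_M V\cdot\langle(L+\delta)\eta,\eta\rangle=\int_M V\cdot\int_M V\eta.$$
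Thus $\int(\lambda+\delta)^{-1}d\mu\leq\int_MV$. Letting $\delta\downarrow0$ shows that $\mu(\{0\})=0$ and $\int\lambda^{-1}d\mu<\infty$. We may therefore define
$$G(\cdot,z)=L^{-1/2}e^{-|z|\sqrt L}\,V=\int_0^\infty(\pi t)^{-1/2}e^{-z^2/4t}\,e^{-tL}V\,dt.$$
The second expression shows that $G\geq0$. The first shows that
$$(-\Delta_N+V)G=2V\delta_{\{z=0\}}$$
as distributions. So $G$ is smooth away from $\operatorname{supp}V\times\{0\}$, and it is positive there by the strong maximum principle. Let $u:N\to(0,1)$ be any smooth function equal to $G/(1+G)$ near $N\setminus Q_1$. By concavity, $\Delta u\leq(1+G)^{-2}VG\leq Vu$ on that set. This proves (i).

For (ii), observe that
$$\int_MG(\cdot,z)^2=\int\lambda^{-1}e^{-2|z|\sqrt\lambda}\,d\mu$$
is bounded in $z$, and tends to zero as $|z|\to\infty$ by dominated convergence. Choose $T>1$ so that it is less than $\e/4$ at $z=\pm T$. Since $G\in L^2(M\times(-T,T))$, the coarea formula provides $\rho>1$ such that $\partial B(p,\rho)\times(-T,T)$ has finite area and the integral of $G^2$ over it is less than $\e/2$. Take $Q=B(p,\rho)\times(-T,T)$.
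\end{proof}

Next we record a density estimate whose constants do not depend on the volume of unit balls. For a set $F$ of locally finite perimeter, $P(F;B)$ denotes its perimeter in $B$, and $P_w(F;B)$ the integral of a weight $w$ against the perimeter measure in $B$. We omit $B$ when it is all of $N$, and write $\partial F$ for the support of the perimeter measure. See \cite{Maggi} for background.

Since $\Ric_N\geq0$, the Sobolev--Poincar\'e inequality \cite{MSC} gives a universal constant $C_0$ such that, for every ball $B=B(y,r)\subset N$,
\begin{equation}\label{isop}
\min\{|B\cap F|,|B\setminus F|\}^{4/5}\leq C_0\,r\,|B|^{-1/5}P(F;B).
\end{equation}

\begin{lma}\label{density}
For each $\Lambda\geq1$ there exists $\theta>0$ such that the following holds. Let $B=B(y,r)$, and let $w>0$ be continuous with $\sup_Bw\leq\Lambda\inf_Bw$. Suppose that for all $t\in(0,r)$,
$$|F\cap B(y,t)|>0\quad\text{and}\quad P_w(F;B)\leq P_w(F\setminus B(y,t);B).$$
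Then $|F\cap B|\geq\theta|B|$.
\end{lma}

\begin{proof}
Let $m(t)=|F\cap B(y,t)|$. We may assume $m(r)\leq\frac12|B|$. For almost every $t$, the hypothesis gives $P(F;B(y,t))\leq\Lambda m'(t)$, and so $P(F\cap B(y,t))\leq(1+\Lambda)m'(t)$. Applying \eqref{isop} on $B$ to $F\cap B(y,t)$, we obtain
$$m(t)^{4/5}\leq C_0(1+\Lambda)\,r\,|B|^{-1/5}m'(t).$$
Integration gives $m(r)\geq(5C_0(1+\Lambda))^{-5}|B|$.
\end{proof}

Our last estimate controls the error term of Lemma \ref{gauss}.

\begin{lma}\label{stability}
Let $U>0$ be smooth on $N$. Suppose $\Gamma\subset N$ is a closed hypersurface with unit normal $\nu$ that is a stable critical point of $\int_\Gamma U^2$. Then for all $\varphi\in W^{1,2}(\Gamma)$,
$$\int_\Gamma\big(|A|^2-\tfrac12H^2\big)\varphi^2+U^2|\nabla(\varphi/U)|^2\leq\int_\Gamma2|\nabla\varphi|^2+2\,\frac{\Delta_NU}{U}\,\varphi^2.$$
\end{lma}

\begin{proof}
Write $f=2\log U$, $H=\operatorname{div}_\Gamma\nu$ and $X=\nabla^\Gamma\log U$. The first and second variation formulae give $H+\partial_\nu f=0$ and
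\begin{equation}\label{second}
0\leq\int_\Gamma\Big(|\nabla\psi|^2-\big(|A|^2+\Ric_N(\nu,\nu)-\nabla^2f(\nu,\nu)\big)\psi^2\Big)U^2
\end{equation}
for every $\psi$. Since $\partial_\nu\log U=-H/2$, we have
$$\Delta_Nf=2U^{-1}\Delta_NU-2|X|^2-\tfrac12H^2,$$
and hence
\begin{align*}
\nabla^2f(\nu,\nu)&=\Delta_Nf-\Delta_\Gamma f-H\partial_\nu f\\
&=2U^{-1}\Delta_NU-2|X|^2-2\operatorname{div}_\Gamma X+\tfrac12H^2.
\end{align*}
Insert this and $\psi=\varphi/U$ in \eqref{second}, discard the Ricci term, and integrate the divergence by parts. The terms involving $\nabla\varphi$ and $X$ are
$$|\nabla\varphi-\varphi X|^2-2\varphi^2|X|^2+4\varphi\langle\nabla\varphi,X\rangle=2|\nabla\varphi|^2-|\nabla\varphi-\varphi X|^2.$$
As $\nabla\varphi-\varphi X=U\nabla(\varphi/U)$, the lemma follows.
\end{proof}

\section{Existence of closed PIC approximations}\label{exist}

In this section we construct the hypersurfaces and prove the four-dimensional results. The weight is $U^2$, where $U=u+c$ for a small constant $c$. The function $u$ keeps a minimiser away from the centre, and the constant keeps it away from infinity.

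\begin{prop}\label{horizon}
In the setting of Section \ref{apriori}, let $R\geq3$. Then there exist $c\in(0,1)$ and a compact smooth domain $E\supset Q_R$ with connected boundary, such that $E$ minimises $P_w$, $w=(u+c)^2$, under perturbations supported within distance $R/2$ of $\partial E$.
\end{prop}

\begin{proof}
For $c\in(0,1)$ and $k\geq6R$, the direct method gives a minimiser $E$ of $P_w$ among sets with $Q_1\subset E\subset Q_k$. We choose first $c$ and then $k$.

\smallskip
\noindent\emph{Step 1: $E$ contains $Q_R$.}
Suppose $y\in\partial E\cap\overline{Q_R}$, and let $B=B(y,4R)$, so that $Q_1\subset B\subset Q_{6R}$. On $B$ we have $\inf_{Q_{6R}}u^2\leq w\leq4$. Comparison with the sets $E\cup B(y,t)$ shows that Lemma \ref{density} applies to $N\setminus E$, with $\Lambda$ independent of $c$ and $k$. Also $|E\cap B|\geq|Q_1|$. Hence \eqref{isop} gives $P_w(E)\geq a$ for some $a>0$ independent of $y$, $c$ and $k$.

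By Lemma \ref{weight}, there is a bounded $Q\supset Q_1$ with $\int_{\partial Q}u^2<a/2$. Fix $c$ so small that $P_w(Q)<a$, and consider only those $k$ with $Q\subset Q_k$. Then $P_w(E)<a$. So $\partial E$ misses $\overline{Q_R}$, and $E\supset Q_R$. We also have
\begin{equation}\label{perbound}
P(E)\leq a/c^2.
\end{equation}

\smallskip
\noindent\emph{Step 2: $E$ is bounded independently of $k$.}
Suppose $y\in\partial E\cap Q_{k/2}$ and $d:=d(y,o)\geq4$. The ball $B=B(y,d/2)$ lies in $Q_k\setminus Q_1$. So Lemma \ref{density} applies to both $E$ and its complement, with $\Lambda=4/c^2$. By \eqref{isop} and the Bishop--Gromov inequality,
$$P(E)\geq\frac{2\theta^{4/5}}{C_0}\cdot\frac{|B|}{d}\geq\frac{2\theta^{4/5}}{4^5C_0}\cdot\frac{|B(o,d)|}{d}.$$
In view of \eqref{superlinear} and \eqref{perbound}, there is $r_1\geq R$, independent of $k$, such that $\partial E\cap Q_{k/2}\subset Q_{r_1}$.

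After increasing $r_1$, independently of $k$, the inequalities \eqref{superlinear}, \eqref{isop} and \eqref{perbound} also show that the ratio $|E\cap B(o,r)|/|B(o,r)|$ is never $\frac12$ for $r\geq r_1$. This ratio is continuous in $r$ and tends to zero at infinity, so it is less than $\frac12$ for all $r\geq r_1$.

Now fix $k\geq6r_1$ so large that $|Q_{r_1}|<\frac12|B(o,k/2)|$. Because $M$ is non-compact, the set $Q_{k/2}\setminus Q_{r_1}$ is connected. It misses $\partial E$, and by the volume bound it cannot lie in $E$. It is therefore disjoint from $E$. Any part of $E$ outside $Q_{k/2}$ could be discarded to reduce $P_w$, so $E\subset Q_{r_1}$.

\smallskip
\noindent\emph{Step 3: conclusion.}
By Steps 1 and 2, $\partial E$ is at distance more than $R/2$ from both $Q_1$ and $N\setminus Q_k$. This gives the stated minimising property. The functional $P_w$ is the perimeter of the smooth metric $(u+c)g_N$, and $\dim N=5<8$, so $\partial E$ is smooth.

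By minimality, $E$ is connected and $N\setminus E$ has no bounded component. As $N\setminus Q_{r_1}$ is connected, so is $N\setminus E$. If $\partial E$ had two components, there would be a loop crossing one of them transversally exactly once. But any loop can be translated vertically off $E$, so this contradicts the homotopy invariance of intersection numbers modulo two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Let $M$ be PIC1 at $p$. The isotropic curvatures of $N$ are non-negative, and are uniformly positive near $\{p\}\times\R$. We can therefore choose $V$ as in Section \ref{apriori} so that they are everywhere at least $3V$.

Given $R\geq3$, take $E$ and $c$ from Proposition \ref{horizon}. Set $U=u+c$ and $\Gamma=\partial E$, with induced metric $h$. Along $\Gamma$ we have $\Delta_NU\leq Vu\leq VU$. By Lemmas \ref{gauss} and \ref{stability},
\begin{align*}
\int_\Gamma2|\nabla\varphi|^2+\iso_h\,\varphi^2
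&\geq\int_\Gamma2|\nabla\varphi|^2+\big(3V+\tfrac12H^2-|A|^2\big)\varphi^2\\
&\geq\int_\Gamma V\varphi^2+U^2|\nabla(\varphi/U)|^2.
\end{align*}
Suppose the last integral vanishes. Then $\varphi/U$ is constant, since $\Gamma$ is connected. The constant is zero, since $\Gamma$ meets the line $\{p\}\times\R$, where $V>0$. Lemma \ref{conformal} now shows that $h$ is conformal to a PIC metric.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
We first show that
\begin{equation}\label{H2}
H_2(M;\R)=0.
\end{equation}
Let $Z$ be a real two-cycle in $M$. By Theorem \ref{existence}, $Z\times\{0\}$ lies in a compact domain $E$ whose boundary $\Gamma$ admits a PIC metric. By Theorem \ref{closed}, $H_2(\Gamma;\R)=0$. Let $E'$ be the closure of $N\setminus E$. The Mayer--Vietoris sequence shows that
$$H_2(E;\R)\oplus H_2(E';\R)\to H_2(N;\R)$$
is injective. For large $T$, the cycle $Z\times\{T\}$ lies in $E'$ and is homologous in $N$ to $Z\times\{0\}$. Injectivity forces both classes to vanish, which proves \eqref{H2}. The hypotheses pass to covering spaces, so \eqref{H2} holds for every cover of $M$.

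The universal cover $\tilde M$ has $\Ric\geq0$, with strict inequality at a point. By the splitting theorem \cite{CG}, it has one end. As it is also simply connected, $H^1_c(\tilde M;\mathbb{K})=0$ for $\mathbb{K}=\Z$ and for $\mathbb{K}=\Z/q$ with $q$ prime. Poincar\'e duality gives $H_3(\tilde M;\mathbb{K})=0$. By the universal coefficient theorem, $H_2(\tilde M;\Z)$ is then torsion-free, and so it vanishes by \eqref{H2}. Also $H_4(\tilde M;\Z)=0$ by non-compactness. The theorems of Hurewicz and Whitehead show that $\tilde M$ is contractible. Its product with $\R$ is then contractible and simply connected at infinity, and so is diffeomorphic to $\R^5$ by Stallings' theorem \cite{Stallings}.

Since $M$ is aspherical and finite-dimensional, $\pi_1(M)$ is torsion-free. It has no subgroup $\Z^2$, because the corresponding cover would be homotopy equivalent to a two-torus, contrary to \eqref{H2}. Every finitely generated subgroup is virtually nilpotent \cite{Milnor,Gromov}. Such a subgroup is virtually cyclic because it contains no $\Z^2$, and is then cyclic because it is torsion-free. Finally, a torsion-free locally cyclic group embeds in $\mathbb{Q}$.
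\end{proof}

Under quadratic volume growth, the hypersurfaces converge to $M$ itself.

\begin{proof}[Proof of Corollary \ref{embed}]
Repeat the proof of Theorem \ref{existence} with $V/j$ in place of $V$ and with $R=j$. This gives functions $G_j$ and $U_j$, and domains $E_j$ whose boundaries $\Gamma_j$ admit PIC metrics. Translate everything vertically so that $o\in\Gamma_j$.

On $B(o,j/2)$, the function $G_j$ is positive and solves $\Delta G_j=j^{-1}VG_j$. Positive harmonic functions on $N$ are constant \cite{Yau75}. So the Harnack inequality and elliptic estimates give $G_j/G_j(o)\to1$ in $C^\infty_{loc}$. It follows that $U_j/U_j(o)\to1$ in $C^\infty_{loc}$.

By the compactness and regularity theory for minimisers, a subsequence of $\Gamma_j$ converges smoothly on compact sets to an area-minimising boundary $\Gamma_\infty\ni o$. Comparison with balls and the Bishop--Gromov inequality give
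$$\operatorname{Area}(\Gamma_\infty\cap B(o,r))\leq5r^{-1}|B(o,r)|\leq10|B(p,r)|\leq Cr^2$$
for large $r$. Using logarithmic cut-off functions in the stability inequality, we find that $A=0$ and $\Ric_N(\nu,\nu)=0$ on $\Gamma_\infty$. Since $\Ric>0$ at $p$, the normal at $o$ is vertical. The component of $\Gamma_\infty$ through $o$ is therefore $M\times\{0\}$. Consequently every compact domain of $M$ embeds in some $\Gamma_j$.

Let $K\subset M$ be a compact connected smooth domain. As $M$ is simply connected, $\pi_1(K)\to\pi_1(K')$ is trivial for some larger such domain $K'$. An embedding of $K'$ in $\Gamma_j$ restricts to an embedding of $K$ that lifts to the universal cover of $\Gamma_j$. By Theorem \ref{closed}, this cover is an open subset of $S^4$.
\end{proof}

\section{Topology under slow volume growth}

In this section $n\geq4$ is arbitrary. By a \emph{$k$-trace} of a symmetric bilinear form we mean its trace over some $k$-dimensional subspace.

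Suppose that \eqref{Ric2} holds and that a distance function $d=d(\cdot,q)$ is smooth at $x$. The second variation formula shows that, for $2\leq k\leq n-1$, the $k$-traces of $\nabla^2d$ on $(\nabla d)^\perp$ are at most $k/d$. The vector $\nabla d$ lies in the kernel of $\nabla^2d$, and $n-2\geq2$. Hence
\begin{equation}\label{trace}
\text{all $(n-1)$-traces of $\nabla^2d$ are at most }(n-1)/d.
\end{equation}
At an arbitrary $x\neq q$, replacing $q$ by the midpoint of a segment from $x$ to $q$ gives a smooth upper support function that satisfies twice this bound.

\begin{prop}\label{quadratic}
Suppose $M^n$, $n\geq4$, is open, satisfies \eqref{Ric2}, and contains no line. Suppose $r_i\to\infty$ and there are points $q_i^\pm$ at distance $r_i$ from $p$ with $d(q_i^+,q_i^-)\geq r_i/2$. Then
$$\limsup_{i\to\infty}r_i^{-2}|B(p,r_i)|>0.$$
\end{prop}

\begin{proof}
The idea is to pull a fixed ball apart towards $q_i^+$ and $q_i^-$, by a flow that cannot shrink hypersurfaces much.

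Pass to a subsequence so that $d(\cdot,q_i^\pm)-r_i\to f^\pm$ locally uniformly. If $f^++f^-\equiv0$, then limits of segments from $p$ to $q_i^\pm$ form a line. So there is a point $y$ at which both functions are differentiable and $\nabla f^++\nabla f^-\neq0$. If $x_i\to y$, any limit of segments from $x_i$ to $q_i^\pm$ is a ray on which $f^\pm$ decreases at unit speed, so it has initial velocity $-\nabla f^\pm(y)$. We can therefore find a small smooth ball $D$ about $y$, a smooth unit vector field $Y$ near $\overline D$, and $\eta>0$, such that for large $i$,
\begin{equation}\label{transverse}
\langle\nabla d(\cdot,q_i^\pm),Y\rangle\geq2\eta\quad\text{almost everywhere near }\overline D.
\end{equation}

Fix a large $i$, and write $r=r_i$, $q^\pm=q_i^\pm$ and $d^\pm=d(\cdot,q^\pm)$. The positive constants $c,C$ below are independent of $i$. If $\nabla d^+=\nabla d^-$ at some $x\in D$, then $d(q^+,q^-)=|d^+(x)-d^-(x)|\leq C$, which is false. So the level sets of $d^+-d^-$ in $D$ have measure zero. We can thus choose $a$ so that the sets
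$$D^+=D\cap\{d^+<d^-+a\},\qquad D^-=D\cap\{d^+>d^-+a\}$$
both have volume $\frac12|D|$.

Let $F$ be a close smooth approximation to $f=\min\{d^+,d^-+a\}$, as in Lemma \ref{smoothing}, near the closure of
$$W=B(p,2r)\cap\{d^+>r/32\}\cap\{d^->r/32\}.$$
By \eqref{trace} and \eqref{transverse}, we may assume that $|\nabla F|\leq1.01$ on $W$, that all $(n-1)$-traces of $\nabla^2F$ are at most $C/r$ on $W$, and that $|\nabla F|\geq\eta$ on $D$. Let $\Psi_\tau$ be the flow of $-\nabla F$, and let $J=[7r/8,15r/16]$. Trajectories from $D$ remain in $W$ up to time $15r/16$. By the first variation of area, for $\tau\in J$ the Jacobian of $\Psi_\tau$ on any hyperplane tangent to $D$ is at least $e^{-C}$.

If $x\in D^\pm$ is not in the cut locus of $q^\pm$, then $f$ is smooth along the segment from $x$ to $q^\pm$, except at $q^\pm$. That segment is a trajectory of $-\nabla f$. By improving the approximation, we may therefore assume that there are subsets of $D^\pm$, of volume at least $\frac13|D|$, on which
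$$d^\pm\circ\Psi_\tau\leq r/7\quad\text{for all }\tau\in J.$$
So for $\tau\in J$ and $s\in[r/5,r/3]$, both $\{d^+\circ\Psi_\tau<s\}$ and its complement fill at least a third of $D$. By the relative isoperimetric inequality in the fixed ball $D$, this set has perimeter at least $c$ in $D$. The Jacobian bound and the coarea formula now give
$$|\Psi_\tau(D)|\geq\int_{r/5}^{r/3}P\big(\{d^+<s\};\Psi_\tau(D)\big)\,ds\geq cr.$$

Finally, $F$ decreases along each trajectory, at rate at least $\eta^2$ while the trajectory is in $D$. So each trajectory spends total time at most $C$ in $D$. By Fubini's theorem,
$$cr^2\leq\int_J|\Psi_\tau(D)|\,d\tau\leq C|B(p,2r)|\leq2^nC|B(p,r)|.\qedhere$$
\end{proof}

The rest of the argument localises that of Wu \cite{Wu} and Shen \cite{Shen}.

\begin{proof}[Proof of Theorem \ref{slow}]
Since $\Ric>0$, there is no line in $M$. By Proposition \ref{quadratic}, there are arbitrarily large $r$ for which the sphere $\{d(\cdot,p)=r\}$ has diameter at most $r/2$. Let $\gamma$ be a ray from $p$, and let $b=\lim_{t\to\infty}(t-d(\cdot,\gamma(t)))$. Then $b\geq r/2$ on this sphere, while $b\leq r/4$ on $B(p,r/4)$.

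For $x\in\overline{B(p,2r)}$, let $\sigma$ be a ray from $x$ asymptotic to $\gamma$. The function $b_s=b(x)+s-d(\cdot,\sigma(s))$ is a smooth lower support for $b$ at $x$, and $\sigma'(0)$ is in the kernel of $\nabla^2b_s$. Let $\kappa>0$ be a lower bound for the left-hand side of \eqref{Ric2} on $B(p,2r+2)$. For $s\geq2$, the second variation formula shows that the $2$-traces of $\nabla^2b_s$ on $\sigma'(0)^\perp$ are at least $\kappa/4-2/s$. Fix $s$ so that this is positive. We also have $\nabla^2b_s\geq-Cg$, uniformly in $x$. For $\Lambda>C$, all $2$-traces of
$$\nabla^2e^{\Lambda b_s}=\Lambda e^{\Lambda b_s}\big(\nabla^2b_s+\Lambda\,db_s\otimes db_s\big)$$
at $x$ are then bounded below by a positive constant independent of $x$.

Apply Lemma \ref{smoothing} to $-e^{\Lambda b}$ and perturb. We obtain a Morse function on $\overline{B(p,r)}$ that is uniformly close to $e^{\Lambda b}$ and whose Hessian has positive $2$-traces. Its critical points have index at most one. A suitable sublevel set is a compact domain in $B(p,r)$ that contains $B(p,r/4)$ and is built from $0$-handles and $1$-handles.

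Since $r$ is arbitrarily large, lifting the handles shows that each compact subset of $\tilde M$ lies in a regular neighbourhood of a finite graph. The graph is null-homotopic and $n\geq4$, so general position gives an ambient isotopy carrying it into a coordinate ball. A further isotopy carries its regular neighbourhood into the same ball. Hence $\tilde M$ is a union of smooth closed balls, each contained in the interior of the next. By the disc theorem, $\tilde M$ is diffeomorphic to $\R^n$.
\end{proof}

\appendix

\section{Smoothing with bounds on partial traces}

The following is a version of the smoothing results of Greene and Wu \cite{GW} and Wu \cite{Wu}. We include the proof in order to have the precise form used above.

\begin{lma}\label{smoothing}
Let $f$ be $\ell$-Lipschitz near a compact set $K\subset M$. Suppose that at each point near $K$ it has a smooth upper support function whose Hessian is at most $Cg$ and has all $k$-traces at most $a$. Then there are smooth functions $f_\e$ near $K$ such that, as $\e\downarrow0$:
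\begin{enumerate}
\item[(i)] $f_\e\to f$ uniformly, and locally smoothly wherever $f$ is smooth;
\item[(ii)] on $K$, $|\nabla f_\e|\leq\ell+o(1)$ and all $k$-traces of $\nabla^2f_\e$ are at most $a+o(1)$;
\item[(iii)] if $Y$ is a smooth vector field with $\langle\nabla f,Y\rangle\geq\eta$ almost everywhere near a compact set $K'\subset K$, then $\langle\nabla f_\e,Y\rangle\geq\eta-o(1)$ on $K'$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $\chi\geq0$ be a radial bump function on $\R^n$ with integral one, and set
$$f_\e(x)=\int_{T_xM}f(\exp_x\e v)\chi(v)\,dv.$$
In a local orthonormal frame $\{e_j\}$, this is an average of the functions $f\circ T_v$, where $T_v(x)=\exp_x(\e\sum v^je_j(x))$. The maps $T_v$ converge smoothly to the identity, uniformly for $v\in\operatorname{supp}\chi$. This gives (i), (iii) and the gradient bound.

We may assume $kC\geq a$. The function $f$ is semiconcave, so its Hessian is a measure with non-positive singular part. The absolutely continuous part is $Cg-S$, where $S\geq0$ has all $k$-traces at least $kC-a$. The singular values of $dT_v$ are $1+O(\e)$ and $S\geq0$, so the $k$-traces of $T_v^*S$ are at least $(1-O(\e))(kC-a)$. By the chain rule,
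$$\nabla^2(f\circ T_v)\leq Cg-T_v^*S+O(\e)g$$
as measures. Thus all $k$-traces of $\nabla^2(f\circ T_v)$ are at most $a+O(\e)$. Averaging over $v$ completes the proof.
\end{proof}

\end{document}
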